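\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\na}{\nabla}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Minimal surfaces in every homotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Minimisation and Teichm\"uller harmonic map flow in general break a map from a surface into several minimal surfaces and lose its homotopy class. We show that for a $C^1$-open and dense set of target metrics the class nevertheless has minimal representatives. More precisely, on every closed manifold of dimension at least four with finite fundamental group there is such a set of smooth metrics for which every homotopy class of maps from every closed surface contains infinitely many minimal immersions. In particular, each element of $\pi_2$ is represented by a single minimal sphere. The main step holds for all metrics: every class contains immersions with arbitrarily small mean curvature.
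\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed connected surface, orientable or not, and let $(N,G)$ be a closed connected Riemannian manifold of dimension $n$. Regard the energy
$$E(u,g)=\frac12\int_M|du|^2\,dv_g$$
as a function of a map $u:M\to N$ and a metric $g$ on $M$. Its non-constant critical points are the branched minimal immersions, and the basic existence question is whether a given homotopy class contains one.

The gradient flow of $E$ was introduced for this purpose by Rupflin and Topping \cite{RT}. Rupflin \cite{R} showed that it meets just two obstacles, the bubbling off of spheres and the collapse of closed geodesics in the domain. The flow can be continued through both \cite{RT2}, but it then decomposes the initial map into pieces. The classical theorems have the same limitation. Schoen--Yau \cite{SY} and Sacks--Uhlenbeck \cite{SU2} assume that the map is incompressible and prescribe only its action on $\pi_1$. For spheres, Sacks and Uhlenbeck \cite{SU} represent a generating set of $\pi_2$, and other classes need not contain a minimiser \cite{Fu}. For a simply connected target these results say little about an individual class.

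Our main result gives minimal representatives of all classes at once.

\begin{thm}\label{thm:1}
Let $N$ be a closed manifold of dimension $n\geq4$ with finite fundamental group. There is a set $\mathcal O$ of smooth metrics on $N$ with the following properties.
\begin{enumerate}
\item[(i)] $\mathcal O$ is open and dense in the $C^1$ topology. Every smooth metric is a $C^1$-limit of metrics in $\mathcal O$ that are conformal to it.
\item[(ii)] For every $G\in\mathcal O$, every closed connected surface $M$ and every continuous $u_0:M\to N$ there is a sequence of minimal immersions $u_j:M\to(N,G)$ homotopic to $u_0$.
\item[(iii)] The $u_j$ are injective outside a null set and their areas tend to infinity. In particular they have infinitely many distinct images.
\end{enumerate}
If finitely many non-empty open subsets of $N$ are given, then $\mathcal O$ and the $u_j$ can be chosen so that each $u_j$ meets all of them.
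\end{thm}

The theorem rests on a statement about arbitrary metrics, which holds for a larger class of targets.

\begin{defn}
An immersion of a compact surface is \emph{$\de$-minimal} if its mean curvature vector $H$, the trace of its second fundamental form $A$, satisfies $|H|<\de$ everywhere. A closed oriented manifold $N$ is (rationally) \emph{inessential} if its fundamental class maps to zero in $H_n(K(\pi_1N,1);\mathbb Q)$. A non-orientable manifold is called inessential if its orientation cover is.
\end{defn}

Manifolds with finite fundamental group are inessential, and so are all products $S^k\times X$ with $k\geq2$.

\begin{thm}\label{thm:2}
Let $N$ be closed and inessential with $n\geq4$, let $G$ be any metric on $N$ and let $\de>0$. Let $\Sigma$ be a compact surface and $u_0:\Sigma\to N$ a continuous map which is a $\de$-minimal immersion near the (possibly empty) boundary. Then $u_0$ is homotopic, relative to a neighbourhood of $\partial\Sigma$, to a $\de$-minimal immersion.
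\end{thm}

For these targets we obtain minimal surfaces one class at a time.

\begin{thm}\label{thm:3}
Theorem \ref{thm:1} holds for every closed inessential $N$ with $n\geq4$, if $\mathcal O$ is allowed to depend on $M$ and on the homotopy class of $u_0$.
\end{thm}

\begin{rmk}
Some metrics must be excluded. By Eells--Wood \cite{EW} there is no harmonic map $T^2\to S^2$ of degree one, so (ii) fails for every product metric on $S^2\times S^{n-2}$. Some topological hypothesis is needed too. If $G$ has curvature at most $-1$, then comparison with large distance spheres in the universal cover shows that every null-homotopic closed immersed surface has $\max|H|\geq2$. These spheres stay strictly convex for $C^1$-nearby metrics, so the conclusions of Theorems \ref{thm:2} and \ref{thm:3} both fail.
\end{rmk}

The recent existence theory in higher codimension is of a different nature. Cheng and Zhou \cite{CZ} find a closed branched minimal surface in every closed manifold of dimension four or five. Nguyen \cite{Ng} finds two in every dimension $n\geq4$, and a dense set of them for $C^\infty$-generic metrics. In dimension three, Chu and Stern \cite{CS} construct minimal surfaces of unbounded genus by doubling. In these results neither the genus nor the homotopy class is prescribed.

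\begin{rmk}
The perturbations used here are small in $C^1$, as in Rifford's closing lemma for geodesics \cite{Ri}, but they are not small in $C^2$. We do not know whether (ii) holds for $C^\infty$-generic metrics, and we do not treat $n=3$.
\end{rmk}

\textbf{Outline of the paper}\\
In Section \ref{sec:attach} we consider the union $U$ of all $\de$-minimal spheres. We show that the mean curvature of any surface can be removed inside $U$ by attaching many null-homotopic spheres through catenoidal necks. This changes neither the domain nor the homotopy class. The model is the smoothing of combs of Koll\'ar--Miyaoka--Mori \cite{KMM}, see also \cite{Go}. The use of many catenoids to balance a force comes from the doubling constructions of Kapouleas \cite{Ka}.

In Section \ref{sec:almost} we prove that $U=N$, which gives Theorem \ref{thm:2}. Otherwise $U$ is $2$-convex, in analogy with the theory of minimal hulls \cite{HL,DF}. A min-max value can then be made to vary continuously within a set of measure zero. This last device is borrowed from Irie--Marques--Neves \cite{IMN}.

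In Section \ref{sec:minimal} we assemble all homotopy classes from finitely many almost minimal pieces. One conformal factor then holds all the assembled surfaces in place.

\section{Attaching spheres}\label{sec:attach}
In this section and the next we fix a closed $(N,G)$ with $n\geq4$ and a number $\de>0$, and set
$$U:=\bigcup\{u(S^2):\ u:S^2\to N\text{ is a $\de$-minimal immersion}\}.$$
A given $\de$-minimal immersion stays $\de$-minimal under diffeomorphisms of $N$ close to the identity, so $U$ is open.

\begin{prop}\label{prop:comb}
Let $u:\Sigma\to N$ be an immersion of a compact surface. Let $W$ be an open subset of the interior of $\Sigma$ such that $u(W)\subset U$ and $|H|<\de$ on $\Sigma\setminus W$. Then $u$ is homotopic, relative to $\Sigma\setminus W$, to a $\de$-minimal immersion.
\end{prop}

As a consequence, surfaces cannot leave $U$ with small mean curvature.

\begin{prop}\label{prop:hull}
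Let $\Sigma$ be the sphere or the closed disc and let $u:\Sigma\to N$ be smooth with $u(\partial\Sigma)\subset U$. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $u$ is an immersion and $|H|<\de$ on $u^{-1}(N\setminus U)$.
\item[(b)] $u$ is a branched minimal immersion, unbranched on $\partial\Sigma$, for a metric which near $N\setminus U$ is a constant multiple of $G$.
\end{enumerate}
Then $u(\Sigma)\subset U$.
\end{prop}

We begin with three computations in normal coordinates about a point $q\in N$. In these coordinates $G=I+O(|y|^2)$ and the Christoffel symbols are $O(|y|)$.

First, let $v$ map a planar domain into a small coordinate ball. Write its Euclidean first fundamental form as $\lambda^2(I+B)$ and suppose $|B|\leq\frac14$. The formula $H=h^{ab}(\partial_{ab}v+\Gamma(\partial_av,\partial_bv))^\perp$, with $h=v^*G$, gives
\begin{equation}\label{est:H}
|H|\leq\lambda^{-2}\big(|\Delta v|+C(|B|+|v|^2)|\na^2v|\big)+C|v|,
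\end{equation}
where the right hand side is Euclidean and $C=C(N,G)$.

Secondly, for a function $w$ of $x\in\R^2$ put $[w]:=|x|^{-2}|w|+|x|^{-1}|\na w|+|\na^2w|$. For $b\geq2a>0$ let $\theta_{a,b}$ be a fixed smooth step function of $\log(|x|/a)/\log(b/a)$, equal to $0$ for $|x|\leq a$ and to $1$ for $|x|\geq b$. Then
\begin{equation}\label{est:cut}
[\theta_{a,b}w]\leq C[w],\qquad|\Delta(\theta_{a,b}w)-\theta_{a,b}\Delta w|\leq\frac{C[w]}{\log(b/a)}.
\end{equation}
A surface tangent at $q$ to a plane $P$ is locally the graph over $P$ of a function $w$ with $[w]$ bounded, and $H=\Delta w+O(|x|)$. Replace $w$ by $\theta_{r^2,r}w$. This \emph{flattens} the surface, meaning that it now contains a disc in $P$ centred at $q$, and it increases $\sup|H|$ by at most $O(1/|\log r|)$.

Thirdly, let $L:\R^2\to\R^n$ be a linear isometry and $\nu$ a unit vector orthogonal to its image. Consider the piece of catenoid
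\begin{equation}\label{eq:cat}
c+Lx\pm\eps\arcosh(|x|/\eps)\,\nu,\qquad\eps\leq|x|\leq r_0.
\end{equation}
Its Euclidean second fundamental form is bounded by $2\eps/|x|^2$, and its points have norm at most $|c|+2|x|$. Applying \eqref{est:H} in a conformal parametrisation we get
\begin{equation}\label{est:cat}
|H|\leq C(r_0+\eps+|c|+|c|^2/\eps).
\end{equation}
We always take $r_0$ so small that $Cr_0<\de/2$. Then \eqref{eq:cat} is $\de$-minimal for small $\eps$, provided $|c|=O(\eps|\log\eps|)$.

\begin{lemma}\label{lem:teeth}
For every compact $Z\subset U$ there are $\de'<\de$ and $r_0>0$ such that the following holds. For each $q\in Z$ and each plane $P\subset T_qN$ there is a null-homotopic immersed sphere with $|H|\leq\de'$ which, in normal coordinates about $q$, contains the disc of radius $r_0$ in $P$.
\end{lemma}

\begin{proof}
Suppose a $\de$-minimal sphere is tangent at $q$ to $P_0$, and let $P_1$ be a plane with $\dim(P_0+P_1)=3$. Flatten the sphere at $q$. In $P_0+P_1$ take a catenoid of waist $\eps$ with axis orthogonal to $P_0$. Its Gauss map omits only the directions of the axis, so after a translation of size $O(\eps)$ it is tangent to $P_1$ at $q$.

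As $\eps\to0$, both sheets of the catenoid converge smoothly to $P_0$ over a fixed small annulus. We may therefore cut them off there and join them to two copies of the flattened sphere, each with a disc removed. By \eqref{est:cat} the result is a $\de$-minimal sphere tangent to $P_1$ at $q$. It is null-homotopic, because it is uniformly close to a map that factors through the folding of $S^2$ onto a disc.

Any two planes, equal or not, are joined by a non-empty chain of such steps. So each pair $(q,P)$ with $q\in U$ is attained by a null-homotopic $\de$-minimal sphere. Diffeomorphisms close to the identity carry this sphere to all nearby pairs. By compactness we obtain spheres for all pairs over $Z$, with $\sup|H|$ uniformly below $\de$ and with uniform bounds on their graph representations at $q$. Flattening them with a common $r$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comb}]
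Give $\Sigma$ the induced metric. Choose $\chi\in C_c^\infty(W,[0,1])$ equal to $1$ on $\{|H|\geq\de\}$ and put $V=\chi H$. Then $\de_1:=\sup|H-V|<\de$. Fix $\de'$ and $r_0$ as in Lemma \ref{lem:teeth} for a compact neighbourhood of $u(\supp\chi)$ in $U$.

\emph{Step 1: a function with logarithmic poles.}
Let $\gamma\in C^\infty(0,\infty)$ equal $\log r$ for $r\leq\frac12$ and vanish for $r\geq1$. The function $k(|x|):=-\Delta\gamma(|x|)$ on $\R^2\setminus\{0\}$ has compact support and integral $2\pi$.

Given a large number $\Lambda$ and a small $\rho>0$, take a maximal $\rho/\Lambda$-separated subset of $\Sigma$. Let $p_j$ be those of its points that lie within distance $2\rho$ of $\supp\chi$, and let $2\pi m_j$ be the area of the Voronoi cell of $p_j$. Define
$$f:=\sum_jm_j\,\gamma\big(\dist(\cdot,p_j)/\rho\big).$$
Away from the $p_j$ we have $\Delta f=-\sum m_j\rho^{-2}k(\dist(\cdot,p_j)/\rho)+O(\rho^2)$. This is a Riemann sum with cells of radius at most $\rho/\Lambda$. Hence, within distance $\rho$ of $\supp\chi$,
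\begin{equation}\label{est:f}
|\Delta f+1|\leq C_0/\Lambda+o(1),
\end{equation}
with $C_0$ independent of $\Lambda$. We fix $\Lambda$ so that $\de_2:=\de_1+C_0\sup|V|/\Lambda<\de$. From now on constants may depend on $\Lambda$, and $o(1)$ refers to $\rho\to0$, uniformly in $j$. Note that $m_j$ is comparable to $\rho^2$.

Let $u_\rho:=\exp_u(fV)$, and let $D_j$ be the disc of radius $\rho/(2\Lambda)$ about $p_j$. Outside these discs $|\na^if|\leq C\rho^{2-i}$ for $i\leq2$. At a point outside the discs we use normal coordinates in domain and target. Then $du_\rho=du+O(\rho)$, $|\na^2u_\rho|\leq C$ and $\Delta u_\rho=H+V\Delta f+O(\rho)$. By \eqref{est:H} and \eqref{est:f}, $u_\rho$ is an immersion there with mean curvature at most $\de_2+o(1)$.

\emph{Step 2: simplifying the map near a pole.}
Use normal coordinates $x$ about $p_j$, and normal coordinates about $u(p_j)$ in which $du(p_j)$ is the inclusion $\R^2\subset\R^n$. Then $V_j:=V(p_j)$ is orthogonal to $\R^2$. On $D_j$ we have
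$$f=m_j\log|x|+f_j,\qquad|f_j|\leq C\rho^2|\log\rho|,\quad|\na f_j|\leq C\rho,\quad|\na^2f_j|\leq C.$$
Put $\sigma=\rho^{7/5}$ and consider the part $|x|\geq\sigma$ of $D_j$. We can write $\exp_{u(x)}(tV(x))=u(x)+tV_j+tF(x,t)$ with $F$ smooth and $F(0,0)=0$. The error $e:=fF(x,f)$ therefore satisfies $[e]\leq C\rho^2|\log\rho|/\sigma=o(1)$. Taylor's theorem gives
$$u+f_jV_j=b+L_0x+w,\qquad b=f_j(0)V_j,\quad L_0=I+V_j\otimes df_j(0),\quad[w]\leq C,$$
and \eqref{est:f} gives $|\Delta w|\leq\de_2+o(1)$. We replace $u_\rho$ by
$$v:=b+L_0x+m_jV_j\log|x|+\theta_{2\sigma,\rho^{6/5}}\cdot(w+e),$$
which agrees with $u_\rho$ for $|x|\geq\rho^{6/5}$. By \eqref{est:cut}, $|\Delta v|\leq\de_2+o(1)$. Moreover $dv=I+V_j\otimes O(\rho^2/|x|)+O(|x|)$. Since $V_j\perp\R^2$, we obtain with $\lambda=1$ that
$$|B|\leq C\big(|x|+\rho^4|x|^{-2}\big),\qquad|\na^2v|\leq C\rho^2|x|^{-2},\qquad|v|\leq C|x|.$$
Thus $|B||\na^2v|\leq C(\rho^2\sigma^{-1}+\rho^6\sigma^{-4})=o(1)$, and by \eqref{est:H} the mean curvature of $v$ is at most $\de_2+o(1)$. These estimates persist if we add to $v$ a term with $[\,\cdot\,]=o(1)$.

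\emph{Step 3: the necks.}
If $V_j=0$ then $v(x)=x$ for $\sigma\leq|x|\leq2\sigma$, and we fill in the flat disc. Otherwise write $m_jV_j=\eps\nu_0$ with $|\nu_0|=1$ and $0<\eps\leq C\rho^2$. Since $L_0^TL_0=I+O(\rho^2)$, there are a linear isometry $L=L_0+O(\rho^2)$ and a unit vector $\nu=\nu_0+O(\rho)$ orthogonal to its image. Consider the catenoid \eqref{eq:cat} with $c=b-\eps\log(2/\eps)\nu$. We have $|b|\leq C\eps|\log\rho|$, hence $|c|\leq C\eps|\log\eps|$, so this catenoid is $\de$-minimal.

We use the expansion $\eps\arcosh(|x|/\eps)=\eps\log(2|x|/\eps)+O(\eps^3|x|^{-2})$, which may be differentiated. On $\sigma\leq|x|\leq2\sigma$ the difference between $v$ and the upper sheet of the catenoid then satisfies
$$[\,\cdot\,]\leq C\big(\rho^2\sigma^{-1}+\rho^3|\log\rho|\sigma^{-2}+\rho^6\sigma^{-4}\big)=o(1).$$
So we can pass from $v$ to the upper sheet with the cut-off $\theta_{\sigma,2\sigma}$. We follow the catenoid through its waist and along its lower sheet. Over $r_0/2\leq|x|\leq r_0$ that sheet converges smoothly to $\R^2$ as $\rho\to0$. We cut it off there and continue with the sphere that Lemma \ref{lem:teeth} provides for $(u(p_j),\R^2)$, with its flat disc removed.

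For small $\rho$ the result is a $\de$-minimal immersion. Each $D_j$ has been replaced by a disc. Up to a homotopy in a coordinate ball, the new disc differs from the old one by a null-homotopic sphere. So the domain is still $\Sigma$, and the homotopy class relative to $\Sigma\setminus W$ is unchanged.
\end{proof}

To deal with branch points we use the following lemma, proved in the appendix.

\begin{lemma}\label{lem:branch}
Let $u$ be a branched minimal immersion of a compact surface, unbranched on the boundary, into a Riemannian manifold of dimension $n\geq4$. For every $\eps>0$ there is an $\eps$-minimal immersion that agrees with $u$ at the branch points and outside any given neighbourhood of them.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:hull}]
Assume (a). If $\Sigma=S^2$, apply Proposition \ref{prop:comb} with $W=u^{-1}(U)$. The resulting sphere lies in $U$ and agrees with $u$ outside $W$, so $W=S^2$.

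If $\Sigma$ is the disc, choose a unit normal field $\nu$ and a function $\zeta(t)$ that equals $t$ near $0$ and has support in a small interval. For small $s>0$ the map
$$S^2=\{|x|^2+t^2=1\}\ni(x,t)\mapsto\exp_{u(x)}\big(s\zeta(t)\nu(x)\big)$$
is an immersion. It sends a neighbourhood of the equator into $U$ and consists of two copies of $u$ elsewhere. So the first case applies.

Assume (b) and suppose $u(x)\notin U$. Lemma \ref{lem:branch} then yields an immersion that satisfies (a) and agrees with $u$ at $x$ and on $\partial\Sigma$. This is impossible.
\end{proof}

\section{Existence of almost minimal surfaces}\label{sec:almost}
\begin{prop}\label{prop:all}
If $N$ is inessential, then $U=N$.
\end{prop}

Theorem \ref{thm:2} follows at once. Since $n\geq4$, Whitney's theorem makes $u_0$ homotopic to an immersion relative to a neighbourhood of $\partial\Sigma$. We then apply Proposition \ref{prop:comb}, taking for $W$ the complement of a thin closed collar.

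For the proof of the proposition we may pass to the orientation cover and assume that $N$ is oriented. An inessential manifold is not aspherical, so by \cite{SU} it contains a branched minimal sphere. By Lemma \ref{lem:branch}, $U\neq\emptyset$. For the rest of this section we suppose that $U\neq N$, and we put $d:=\dist(\cdot,N\setminus U)$.

We call a smooth function $f$ \emph{strictly $2$-convex} if $\tr_P\Hess f>0$ for all tangent $2$-planes $P$. If $u$ is a branched minimal immersion, then $f\circ u$ is subharmonic, and strictly so away from the branch points. Hence $f\circ u$ has no interior local maximum.

\begin{lemma}\label{lem:convex}
There is $d_0>0$ such that on every compact subset of $\{0<d<d_0\}$ the function $d^{-2}$ is a uniform limit of functions that are smooth and strictly $2$-convex near this subset.
\end{lemma}

\begin{proof}
The function $d$ is locally semiconcave on $U$. By Alexandrov's theorem, at almost every $x$ it has a second order expansion and its gradient has a first order expansion. At such a point $|\na d|=1$ and $\Hess d(\na d,\cdot)=0$. If $d(x)<d_0$ and $d_0$ is small, comparison with the distance from a nearest point $y\in N\setminus U$ gives $\Hess d\leq2/d$. We claim that
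\begin{equation}\label{est:trace}
\kappa:=\tr_P\Hess d\leq-\de/2\qquad\text{for all planes }P\perp\na d(x).
\end{equation}

Suppose not. Then there is $b>0$ with $|2b-\kappa|<\de/2$. Consider the surface
$$S:\quad P\ni z\mapsto\exp_x\Big(z+\tfrac12\big(b|z|^2-\Hess d(z,z)\big)\na d(x)\Big).$$
On $S$ we have $d=d(x)+\frac b2|z|^2+o(|z|^2)$. At $x$ the mean curvature of $S$ has norm less than $\de/2$. The eigenvalues of $\Hess d|_P$ are at most $2/d(x)$ and have sum greater than $-\de/2$, so also $|A|\leq C/d(x)$ at $x$.

Extend $\xi=\exp_x^{-1}y$ by parallel transport along the geodesics issuing from $x$, and put $\Theta(p)=\exp_p\xi(p)$. This map moves points by at most $d(x)$. It therefore sends $x$ to $y$ and a punctured neighbourhood of $x$ in $S$ into $U$. By the Jacobi equation, $d\Theta(x)$ is an isometry up to $O(d(x)^2)$. Since $\Theta$ depends smoothly on $\xi$ and is the identity for $\xi=0$, also $\na d\Theta(x)=O(d(x))$. So the mean curvature of $\Theta(S)$ at $y$ is at most
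$$\de/2+Cd(x)^2|A|+Cd(x)\leq\de/2+Cd_0<\de.$$
A small disc about $y$ in $\Theta(S)$ now contradicts Proposition \ref{prop:hull}. This proves \eqref{est:trace}.

An arbitrary plane $P$ has an orthonormal basis $e_1$, $\cos\alpha\,e_2+\sin\alpha\,\na d$, where $e_1,e_2,\na d$ are orthonormal. Hence $\tr_P\Hess d\leq-\frac\de2\cos^2\alpha+\frac2d\sin^2\alpha$. For $d_0\leq2/\de$ it follows that
$$\tr_P\Hess(d^{-2})=6d^{-4}\sin^2\alpha-2d^{-3}\tr_P\Hess d\geq\de d^{-3}.$$

We smooth by the Riemannian convolution of Greene and Wu \cite{GW}, that is, we average $d^{-2}(\exp_x\xi)$ against a radial mollifier in $\xi\in T_xN$. In a local orthonormal frame this is an average of functions $d^{-2}\circ\Theta_\xi$, where the maps $\Theta_\xi$ are $C^2$-close to the identity. Near the given compact set $d^{-2}$ is Lipschitz and its Hessian is bounded below. Choose an orthonormal basis of $P$ whose images under $d\Theta_\xi$ are orthogonal, with squared lengths $l_1\geq l_2$ close to $1$. The chain rule gives, almost everywhere,
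$$\tr_P\Hess(d^{-2}\circ\Theta_\xi)\geq l_2\,\de d_0^{-3}-C(l_1-l_2)-o(1)\geq\tfrac12\de d_0^{-3}.$$
The singular part of the Hessian of a semiconvex function is non-negative. So for every smooth plane field this inequality holds in the sense of distributions, and it passes to the average.
\end{proof}

\begin{lemma}\label{lem:trap}
There is a non-empty compact domain $K\subset U$ with smooth boundary, not necessarily connected, with the following properties.
\begin{enumerate}
\item[(i)] For every neighbourhood $K'$ of $K$ there is $\psi\in C^\infty(N,[0,1])$, equal to $0$ near $K$ and to $1$ outside $K'$, such that for all $\tau\geq0$ every non-constant harmonic sphere for $G_\tau:=e^{2\tau\psi}G$ lies in $K$.
\item[(ii)] The inclusion of each component of $K$ is injective on $\pi_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $a>0$ with $4a<\min(d_0,\max d)$. Let $f$ be a close strictly $2$-convex approximation of $d^{-2}$ on $Z:=\{a\leq d\leq4a\}$, and let $b$ be a regular value of $f$ close to $(2a)^{-2}$. Put $K:=\{d\geq4a\}\cup\{x\in Z:f(x)\leq b\}$.

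Choose $b'>b$ so close to $b$ that $\{b\leq f\leq b'\}\subset K'\cap\{\frac32a<d<3a\}$. Let $\zeta$ be a smooth non-decreasing function, equal to $0$ near $(-\infty,b]$ and to $1$ near $[b',\infty)$. Let $\psi=\zeta\circ f$, extended by $0$ and $1$ outside $Z$. Taking traces with respect to $G$,
$$\tr_P\Hess^{G_\tau}f=\tr_P\Hess f+2\tau\zeta'(f)\big(|\na f|^2-|\na^Pf|^2\big)>0,$$
so $f$ is strictly $2$-convex for $G_\tau$.

Let $u$ be a branched minimal immersion for $G_\tau$. We allow a sphere, or a disc that is unbranched on its boundary and maps the boundary into $K$. We claim that $u$ lies in $K$. By Proposition \ref{prop:hull}, $a_0:=\min d\circ u>0$. Suppose that $a_0\leq\frac54a$, and let $\tilde f$ be a close strictly $2$-convex approximation of $d^{-2}$ on $\{a_0\leq d\leq\frac32a\}$. There $G_\tau$ is a constant multiple of $G$, yet $\tilde f\circ u$ has an interior local maximum. This is impossible, so $a_0>\frac54a$. If $u$ left $K$, then $f\circ u$ would now have an interior local maximum. This proves the claim.

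Harmonic spheres are weakly conformal, so (i) follows. For (ii), take a smooth Jordan curve in the interior of $K$ that is null-homotopic in $N$. By Morrey \cite{Mo} it bounds a disc which is continuous up to the boundary and is a branched minimal immersion for $G$ in the interior. The claim, applied with $\tau=0$ to slightly smaller discs, shows that this disc lies in $K$.
\end{proof}

We next construct a family of spheres that cannot be pushed into $K$. Take a smooth triangulation of $N$ with $K$ as a subcomplex and subdivide it barycentrically twice. Let $Y$ be the union of $K$ and the $1$-skeleton. A \emph{family} is a smooth map $h:S^2\times D^m\to N$ with $h(S^2\times\partial D^m)\subset Y$, where $D^m$ is the closed unit ball and $\partial D^0=\emptyset$. We write $h_t=h(\cdot,t)$.

\begin{lemma}\label{lem:family}
There are $m\geq0$, a family $h$, a neighbourhood $K'$ of $K$ and $\eps_0>0$ with the following property. Suppose that a family $h'$ is obtained from $h$ by an orientation preserving reparametrisation of the spheres, followed by a homotopy relative to $S^2\times\partial D^m$. Then for some $t$ the $G$-energy of $h_t'$ on the preimage of $N\setminus K'$ is at least $\eps_0$.
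\end{lemma}

\begin{proof}
We denote the universal cover, and preimages in it, by a tilde. By Lemma \ref{lem:trap}(ii) the components of $\tilde K$ are simply connected.

\emph{Step 1: $H_k(\tilde N,\tilde K)\neq0$ for some $k\geq2$.}
Suppose not. Attach cells of dimension at least three to $K$ to obtain a space $K^+$ with aspherical components, and let $N^+=N\cup K^+$. Then $\pi_1N^+=\pi_1N$ and the components of $\tilde K^+$ are contractible. By excision $H_k(\tilde N^+,\tilde K^+)=0$ for $k\geq2$. Hence $\tilde N^+$ is contractible, and $N\to N^+$ is the classifying map. But $K\neq N$, so the fundamental class is non-zero in $H_n(N,K;\mathbb Q)=H_n(N^+,K^+;\mathbb Q)$. It is therefore non-zero in $H_n(N^+;\mathbb Q)$, although $N$ is inessential.

\emph{Step 2: the family.}
Collapse each component of $\tilde K$ to a point and choose a maximal tree in the resulting $1$-skeleton. Let $L\subset\tilde Y$ be the union of $\tilde K$ and the edges of this tree. Then $L$ is simply connected and $H_k(\tilde N,L)\cong H_k(\tilde N,\tilde K)$ for $k\geq2$. Let $k=m+2$ be the least degree in which this group is non-zero.

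By the relative Hurewicz theorem, a non-zero class is represented by a map $(D^k,\partial D^k)\to(\tilde N,L)$. If $m\geq1$, we precompose with a map $(S^2\times D^m,S^2\times\partial D^m)\to(D^k,\partial D^k)$ of degree one, obtained by collapsing the complement of a half-ball at the boundary. If $m=0$, we use that $\pi_2(\tilde N)\to\pi_2(\tilde N,L)$ is onto. In both cases the class is represented by a map $\tilde h:(S^2\times D^m,S^2\times\partial D^m)\to(\tilde N,L)$.

Let $\lambda_v$ be a smooth partition of unity subordinate to the open stars of the vertices $v$, lifted to $\tilde N$. The map $x\mapsto\sum\lambda_v(x)v$ is smooth, is linearly homotopic to the identity, and sends a neighbourhood of each subcomplex into that subcomplex. Composing it with a smooth approximation of $\tilde h$, we may assume that $\tilde h$ is smooth. Let $h$ be its projection to $N$.

\emph{Step 3: the lower bound.}
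Let $X$ be the simplicial complex obtained from $\tilde N$ by identifying all vertices of $\tilde K$ to one vertex $o$. We realise $X$ in $\ell^2$ with the vertices as orthonormal basis vectors. Let $R$ be the union of the closed simplices meeting $\tilde K$, and $R'$ the union of the others. Then $X$ is the union of $R'$ and the cone over $R\cap R'$. By our choice of triangulation $R$ deformation retracts onto $\tilde K$. So by excision $H_k(\tilde N,\tilde K)\cong H_k(X,o)$, and this group injects into $H_k(X,X^{(1)})$, where $X^{(1)}$ is the $1$-skeleton.

The functions $\lambda_v$ define a Lipschitz map $c:\tilde N\to X$ which is linearly homotopic to the simplicial projection. It sends $\tilde Y$ into $X^{(1)}$, and it is constant on $\tilde K'$ for some neighbourhood $K'$ of $K$. For $h'$ as in the statement, the maps $w_t:=c\circ\tilde h'_t$ thus represent a non-zero class in $H_k(X,X^{(1)})$. They take values in a finite subcomplex.

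Suppose that the conclusion fails, so that every $w_t$ has energy at most $C\eps_0$. For $0<s\leq\pi$ let $w_t^s(x)$ be the mean of $w_t$ over the geodesic ball $B_s(x)\subset S^2$, and let $w^0_t=w_t$. Put $\eta=1/(3n+3)$. If $\eps_0$ is small, the Poincar\'e inequality shows that $w_t^s(x)$ is within $\eta$ of a point of $w_t(S^2)$.

For $y$ within $\eta$ of a point $p\in X$ define
$$\Pi(y)_v:=\frac{(y_v-\eta)_+}{\sum_{v'}(y_{v'}-\eta)_+}.$$
The denominator is at least $\eta$, since some coordinate of $p$ is at least $3\eta$. Also $y_v>\eta$ implies $p_v>0$, so $\Pi(y)$ lies in the smallest simplex containing $p$. Therefore $\Pi\circ w^s$ is a homotopy of maps of pairs into $(X,X^{(1)})$. For $s=0$ it is linearly homotopic to $w$. For $s=\pi$ it factors through $(D^m,\partial D^m)$, which has no homology in degree $m+2$. This is a contradiction.
\end{proof}

We need the following min-max theorem of Jost \cite[Theorem 4.2.1]{Jo}. It also follows from \cite[Theorem 1.1 and Lemma 1.4]{La}.

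\begin{thm}\label{thm:jost}
Let $h:S^2\times D^m\to N$ be a smooth map into a closed Riemannian manifold. Let $\omega$ be the infimum of $\max_tE(h_t')$ over all smooth $h'$ homotopic to $h$ relative to $S^2\times\partial D^m$. If $\omega>E(h_t)$ for all $t\in\partial D^m$, then $\omega$ is a finite sum of energies of harmonic maps $S^2\to N$.
\end{thm}

We combine it with a fact proved in the appendix.

\begin{lemma}\label{lem:sard}
The set of finite sums of energies of harmonic maps $S^2\to(N,G)$ has measure zero.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:all}]
Take $h$, $K'$ and $\eps_0$ from Lemma \ref{lem:family}, and then $G_\tau$ from Lemma \ref{lem:trap}. We may assume that $h_t(S^2)\subset Y$ for $|t|\geq\frac12$. For such $t$ the $G_\tau$-area of $h_t$ is independent of $\tau$. Let $E_0:=1+\max_t\operatorname{Area}_G(h_t)$ and choose $\tau_*\geq0$ with $e^{2\tau_*}\eps_0>E_0+1$.

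We first reparametrise so that energy is close to area, as in \cite{CM}. Let $\tau(t)\geq0$ be smooth, equal to $0$ for $|t|\leq\frac12$ and to $\tau_*$ for $|t|=1$. For small $\eps>0$ the metrics $h_t^*G_{\tau(t)}+\eps g_{S^2}$ all have area less than $E_0$. Their normalised uniformising maps depend smoothly on $t$, see \cite{AB}. After composing with them, $h_t$ has $G_{\tau(t)}$-energy at most $E_0$.

Let $\omega(\tau)$ be the min-max value of this family for the metric $G_\tau$. It is continuous, because $G_\tau\leq G_{\tau'}\leq e^{2(\tau'-\tau)}G_\tau$ for $\tau\leq\tau'$. We have $\omega(0)\leq E_0$, while Lemma \ref{lem:family} gives $\omega(\tau_*)\geq e^{2\tau_*}\eps_0$. So $\omega$ takes every value in $(E_0,E_0+1)$ on $[0,\tau_*]$.

For $\tau\leq\tau_*$ the boundary spheres have $G_\tau$-energy at most $E_0$. By Theorem \ref{thm:jost}, each value in $(E_0,E_0+1)$ is thus a sum of energies of non-constant harmonic spheres for some $G_\tau$. By Lemma \ref{lem:trap} these spheres lie in $K$, near which $G_\tau=G$. This contradicts Lemma \ref{lem:sard}.
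\end{proof}

\section{Existence of minimal surfaces}\label{sec:minimal}
The mean curvature of a single embedded surface is easily cancelled by a conformal factor. We have to treat infinitely many overlapping surfaces at once, and in a way that survives $C^1$-small changes of the metric. We use the following criterion. In it, vectors at nearby points are compared by parallel transport.

\begin{prop}\label{prop:pin}
There is $\eta_0=\eta_0(n)>0$ such that the following holds. Let $\mu,C_0>0$. For each small $\ell>0$ let $\psi_\ell\in C^\infty(N)$ satisfy $\norm{\psi_\ell}_{C^1}\leq C_0$, and let $\mathcal F_\ell$ be a set of immersions $u:M\to(N,G)$ of closed surfaces such that
\begin{enumerate}
\item[(a)] $|\na^jA|\leq C_0\ell^{-j}$ for $j=0,1,2$;
\item[(b)] for all $x$ outside a set which meets each intrinsic disc of radius $\ell$ in area at most $C_0\ell^4$, and for all normal vectors $v$ at $x$ with $|v|\leq\mu\ell^2$,
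$$\big|H(x)-2\na\psi_\ell(\exp v)+\ell^{-2}v\big|\leq\eta_0\mu.$$
\end{enumerate}
Then for every sufficiently small $\ell$ the metric $e^{2\psi_\ell}G$ has a $C^1$-neighbourhood with the following property. For every smooth $G'$ in it and every $u\in\mathcal F_\ell$ there is a smooth normal field $\phi$, with $|\phi|\leq\mu\ell^2$ and $|\na\phi|\leq\mu\ell$, for which $\exp_u\phi$ is a $G'$-minimal immersion.
\end{prop}

\begin{proof}
For normal fields along $u$ we use the norms
$$\norm f:=\sup_x\Big(\ell^{-2}\int_{B_\ell(x)}|f|^4\Big)^{1/4},\qquad\norm\phi_*:=\ell^{-2}\sup|\phi|+\ell^{-1}\sup|\na\phi|+\norm{\na^2\phi}.$$
Let $\Delta$ be the Laplacian of the normal connection. The operator $\Delta-\ell^{-2}$ is invertible. We claim that for small $\ell$
\begin{equation}\label{est:linear}
\norm\phi_*\leq C_1\norm{\Delta\phi-\ell^{-2}\phi},\qquad C_1=C_1(n).
\end{equation}
Rescale lengths by $\ell^{-1}$. By (a), the surface and its normal bundle become uniformly close to flat on discs of radius $3$, and discs of radius $R$ have area at most $Ce^{R/2}$. Test the equation $\Delta\phi-\phi=f$ with $\phi w$, where $w=e^{-\dist(x,\cdot)}$. This gives
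$$\int(|\na\phi|^2+|\phi|^2)w\leq\int(|f|+|\na\phi|)|\phi|w,$$
and so $\int|\phi|^2w\leq2\int|f|^2w\leq C\norm f^2$. Interior $W^{2,4}$ estimates and the embedding $W^{2,4}\subset C^1$ now give \eqref{est:linear}. We set $\eta_0=1/(4C_1)$.

Let $\norm\phi_*\leq\mu$ and $\sigma:=\norm{G'-e^{2\psi_\ell}G}_{C^1}$. Multiply the $G'$-mean curvature of $\exp_u\phi$ by $e^{2\psi_\ell}$, transport it back to $u$, and project it to the normal bundle. For small $\ell$ and $\sigma$ the result vanishes only if $\exp_u\phi$ is $G'$-minimal. It has the form
$$H+\Delta\phi-2\big(\na\psi_\ell(\exp\phi)\big)^\perp+Q(\phi),\qquad|Q(\phi)|\leq C(\ell+\sigma)(1+|\na^2\phi|),$$
where $Q$ is affine in $\na^2\phi$ and $C$ is independent of $u$ and $\ell$. Indeed, the $G$-mean curvature of the graph differs from $H+\Delta\phi$ by at most $C(|\phi|+|\na\phi|)(1+|\na^2\phi|)+C|\na A||\phi|$. The conformal factor contributes $-2$ times the normal part of $\na\psi_\ell$. The passage to $G'$ contributes $O(\sigma(1+|\na^2\phi|))$.

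So we must solve $\Delta\phi-\ell^{-2}\phi=\mathcal R(\phi)$, where
$$\mathcal R(\phi):=-\big(H-2\na\psi_\ell(\exp\phi)+\ell^{-2}\phi\big)^\perp-Q(\phi).$$
The bracket is bounded by $\eta_0\mu$ off the exceptional set in (b), and by a constant on it. Hence
$$\norm{\mathcal R(\phi)}\leq2\eta_0\mu+C(\ell^{1/2}+\sigma)\leq\mu/C_1$$
for small $\ell$ and $\sigma$. Thus $(\Delta-\ell^{-2})^{-1}\mathcal R$ maps the convex set $\{\norm\phi_*\leq\mu\}$ to itself. This set is compact in $C^1$. On it, convergence in $C^1$ implies weak convergence in $W^{2,4}$, and hence weak convergence of $\mathcal R(\phi)$ in $L^4$. So the map is continuous in $C^1$, and Schauder's theorem provides a fixed point. It is smooth by elliptic regularity.
\end{proof}

The surfaces to which we apply this are built from finitely many pieces. Fix disjoint smoothly embedded loops $c_0,\dots,c_p:S^1\to N$, with $c_0$ null-homotopic.

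\begin{defn}
A \emph{block} is a compact connected surface with non-empty boundary, together with a continuous map to $N$. Each boundary circle is parametrised by $S^1$, carries a label $(i,+)$ or $(i,-)$, and is mapped by $c_i$. An \emph{assembly} is a closed connected surface, with its map to $N$, obtained from finitely many copies of blocks by gluing circles labelled $(i,+)$ to circles labelled $(i,-)$ by means of the parametrisations.
\end{defn}

\begin{lemma}\label{lem:blocks}
Let $\pi_1N$ be finite and let the $c_i$ represent all free homotopy classes of loops. Then there is a finite list of blocks, including a disc $D_*$, with the following property. Every map from a closed connected surface to $N$ is homotopic to assemblies that consist of arbitrarily many copies of these blocks and contain $D_*$ exactly once.
\end{lemma}

\begin{proof}
Let $D$ be a disc block with label $(0,+)$, and list a second copy of it as $D_*$. The group $\pi_2N=H_2(\tilde N)$, based at a point of $c_0$, is finitely generated. Let $\alpha$ run through a finite set that contains $0$ and generates it as a semigroup. Let $Z_\alpha$ be the annulus with labels $(0,+)$ and $(0,-)$, mapped by the constant homotopy of $c_0$ with a sphere in the class $\alpha$ inserted. Chains of these annuli ending in $D$, or in $D_*$, realise all relative homotopy classes of discs bounded by $c_0$. Using $Z_0$, the chains can be made arbitrarily long.

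Every closed surface can be cut along two-sided circles into discs, annuli, pairs of pants and M\"obius bands. After a homotopy each circle is mapped by some $c_i$, and we label its two sides by $(i,\pm)$. There are finitely many types of pieces with labelled and parametrised boundary. Give each type a cell structure with one $2$-cell and all vertices on the boundary. As $\pi_1N$ is finite, the restriction of a map to the $1$-skeleton lies in one of finitely many homotopy classes relative to the boundary.

For each class that occurs choose one extension to the piece which agrees with $D$ on a disc in the $2$-cell. Remove that disc, label the new circle $(0,-)$, and add the result to the list. Any other extension differs from the chosen one by an element of $\pi_2N$. So up to homotopy it is obtained by filling the hole with one of the above chains. We let exactly one chain end in $D_*$.
\end{proof}

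\begin{prop}\label{prop:wells}
Let $N$ be inessential with $n\geq4$, and let a finite list of blocks with $J$ boundary circles in total be given. For every metric $G$, every $\mu>0$ and all small $\ell$, there are a function $\psi_\ell$ and immersions of the blocks, homotopic to the given maps relative to the boundary, such that
\begin{enumerate}
\item[(i)] all assemblies are smooth immersions, and the set $\mathcal F_\ell$ of these immersions satisfies (a) and (b) of Proposition \ref{prop:pin}, with $C_0$ independent of $\ell$;
\item[(ii)] $\norm{\psi_\ell}_{C^1}\leq C(n,J)\mu$.
\end{enumerate}
\end{prop}

The function $\psi_\ell$ will be a narrow quadratic well along each block. The only difficulty is near the loops $c_i$, where several blocks merge and have to share one well.

\begin{proof}
Number the boundary circles $e=1,\dots,J$ and put $\kappa_e=4e$. Let $\de=\eta_0\mu/2$ and $\eta=\eta_0/(20J)$, so that $\mu\kappa_e\eta<\de/2$.

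\emph{Step 1: almost minimal blocks.}
The normal bundle of $c_i$ has rank at least three, so it has two orthonormal sections $\xi$ and $\nu$. Let $k$ be the part of the curvature vector of $c_i$ that is orthogonal to $\xi$. The thin annulus
$$a_i(\theta,s):=\exp_{c_i(\theta)}\big(s\xi-\tfrac12s^2k\big)$$
has vanishing mean curvature along $s=0$. We extend $\nu$ to a unit normal field of $a_i$. By the graph of a function $y(s)$ we mean $\exp_{a_i}(y(s)\nu)$.

If the circle $e$ has label $(i,\pm)$, we map a collar of it to the graph of $y_e^0(s)=\frac12\mu\kappa_e\eta s^2$ over $0\leq\pm s\leq s_0$. For small $s_0$ these collars are $\de$-minimal, and they are embedded and disjoint away from $s=0$. After shrinking them, Theorem \ref{thm:2} extends them to $\de$-minimal immersions of the blocks in the given relative homotopy classes.

Now make a small generic perturbation away from the boundary. Since $n\geq4$, the interiors of the blocks then meet each other and themselves only in finitely many transverse double points, and a neighbourhood of $\bigcup c_i$ meets the blocks only in unperturbed parts of their collars.

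\emph{Step 2: the shape of the blocks where they merge.}
Let $\beta:\R\to[0,1]$ be smooth, equal to $0$ near $(-\infty,0]$ and to $1$ on $[1,\infty)$. The solution of $Y''=Y+\eta\beta$ that vanishes for $t\leq0$ tends to infinity, so there is $T\geq1$ with $Y(T)\geq1$. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ for $t\leq T$ and to $0$ for $t\geq T+1$. We continue $Y$ past $T$ as the solution of
\begin{equation}\label{eq:Y}
Y''=\chi Y+\eta\beta.
\end{equation}
Then $Y\geq1$ on $[T,\infty)$, and $Y-\frac12\eta t^2$ is affine on $[T+1,\infty)$. These choices depend only on $n$ and $J$.

Put $r=\mu\ell^2$ and $t=|s|/\ell$. Replace $y_e^0$ by $y_e:=\kappa_er\,Y(t)$. For $t\geq T+1$ the difference $y_e-y_e^0$ is affine with coefficients $O(\ell)$, and we cut it off at a small fixed distance from $s=0$.

Near its boundary each block now coincides with one half of the annulus $a_i$. So all assemblies are smooth immersions, and they satisfy (a). Outside $\{t\leq T+1\}$ the blocks have changed by $O(\ell)$ in $C^2$, so there $|H|<\de$ for small $\ell$.

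\emph{Step 3: the conformal factor.}
Let $\zeta$ be a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The \emph{well} of radius $\rho$ and weight $w$ along a surface is the function given in normal exponential coordinates by
$$\exp_xv\mapsto w(x)\,\zeta(|v|/\rho)\,\frac{|v|^2}{4\ell^2}.$$
For an immersed surface we sum over the sheets. Let $R=4JY(T+1)+3$, and let $\psi_\ell$ be the sum of the following wells:
\begin{itemize}
\item along each annulus $a_i$, the well of radius $Rr$ and weight $\chi(t)$;
\item along each block, the well of radius $r$ and weight $1-\chi(t)$, the weight being $1$ outside the collars.
\end{itemize}
Each well is smooth and of size $O(\ell^2)$, and its gradient is at most $CR\mu+O(\ell)$. At most $J+2$ of them overlap. This proves (ii).

It remains to check (b). As exceptional set we take the discs of radius $Cr$ about the preimages of the double points, with $C$ large. Each has area $O(\ell^4)$. Let $x$ be any other point of a block and let $v$ be a normal vector at $x$ with $|v|\leq r$.

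No other sheet of a block contributes to $\psi_\ell$ near $\exp v$. Away from the $c_i$ this follows from transversality. Near $c_i$, the weight $1-\chi$ vanishes unless $t\geq T$. A point of a collar with $t\geq T$ is at distance more than $3r$ from every other collar. For collars on the same side this holds because $|y_e-y_{e'}|\geq4r$ there and the slopes are small. For collars on opposite sides it holds because $\ell\gg r$.

If $x$ is outside the collars, or if $t\geq T+2$, it follows that $2\na\psi_\ell(\exp v)=\ell^{-2}v$. Then (b) reduces to $|H|\leq\eta_0\mu$, which holds.

Suppose finally that $x$ lies in the collar of $e$ and $t\leq T+2$. The slope of $y_e$ is $O(\ell)$ there. Relative to $a_i$, the point $\exp v$ therefore has normal component $y_e\nu+v+o(r)$, and its foot point has parameter $t+o(1)$. Thus
\begin{align*}
2\na\psi_\ell(\exp v)&=\ell^{-2}\big(\chi\,(y_e\nu+v)+(1-\chi)v\big)+o(1)=\ell^{-2}v+\mu\kappa_e\chi Y\nu+o(1),\\
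H(x)&=\mu\kappa_eY''\nu+o(1).
\end{align*}
By \eqref{eq:Y}, the expression in (b) equals $\mu\kappa_e\eta\beta\nu+o(1)$. Its norm is less than $\eta_0\mu$ for small $\ell$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:1} and \ref{thm:3}]
For Theorem \ref{thm:1} we use the blocks of Lemma \ref{lem:blocks}. For Theorem \ref{thm:3} we homotope $u_0$ to agree with $D_*$ on a disc, and use as blocks the complement of this disc, $Z_0$ and $D_*$. In both cases the list does not depend on the metric.

Given $G$ and $\mu$, Propositions \ref{prop:wells} and \ref{prop:pin} provide a conformal metric $e^{2\psi_\ell}G$ with $\norm{\psi_\ell}_{C^1}\leq C(n,J)\mu$, and a $C^1$-open neighbourhood of it in which every assembly has a minimal normal graph. Let $\mathcal O$ be the union of these neighbourhoods over all $G$ and $\mu$. Then (i) and (ii) of Theorem \ref{thm:1} hold. The areas tend to infinity with the number of blocks used.

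Since $D_*$ occurs only once, and $\ell$ is small, each of our minimal immersions has an open set of points at which it passes through its image only once. Consider the set of points $x$ for which the germ of the surface at $x$ coincides with its germ at some $x'\neq x$. This set is open. It is also closed, because by unique continuation two minimal germs with contact of infinite order coincide. As $M$ is connected, the set is empty. For the same reason, distinct minimal germs meet in a null set. So the immersions are injective outside a null set, and their images have areas tending to infinity. This proves (iii).

For the last statement, choose a small $\de$-minimal disc in each of the given open sets. In Step 1 above, first homotope $D_*$ so that it contains these discs, and apply Theorem \ref{thm:2} to their complement in $D_*$. The rest of the proof is unchanged.
\end{proof}

\appendix
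\section{Appendix}
\subsection{Proof of Lemma \ref{lem:branch}}
Use a conformal coordinate $z$ centred at a branch point and normal coordinates about its image. We write $\cdot$ for the complex bilinear Euclidean product. By the standard expansion at a branch point, see \cite{GOR}, $\partial_zu=z^{m-1}(a+o(1))$ with $a\neq0$ and $m\geq2$. So $|u|=O(|z|^m)$. Harmonicity and conformality give
$$\Delta u=O(|z|^{3m-2}),\qquad\partial_zu\cdot\partial_zu=O(|z|^{4m-2}).$$
By the first estimate, the Taylor polynomial of $\partial_zu$ of degree $3m-2$ is holomorphic. Thus
$$\partial_zu=z^{m-1}\Phi(z)+O(|z|^{3m-1}),$$
with $\Phi$ holomorphic and $\Phi(0)=a$. By the second estimate $\Phi\cdot\Phi=O(|z|^{2m})$. The null cone is smooth at $a$, so after a holomorphic change of order $z^{2m}$ we may assume $\Phi\cdot\Phi=0$ near $0$.

The holomorphic bundle $\Phi^\perp/\mathbb C\Phi$ has rank $n-2\geq2$ and carries a non-degenerate quadratic form. It therefore has a nowhere vanishing local null section. In other words, there is a holomorphic $\Psi$, pointwise independent of $\Phi$, with $\Psi\cdot\Psi=\Psi\cdot\Phi=0$.

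Let $\chi$ be a cut-off function equal to $1$ on $\{|z|\leq r\}$ and supported in $\{|z|<2r\}$. For $0<s\leq1$ put
$$u_s:=u+2s\chi\operatorname{Re}\int_0^z\Psi.$$
On $\{|z|\leq r\}$, the derivative $\partial_zu_s$ is the null vector $z^{m-1}\Phi+s\Psi$ up to $O(|z|^{3m-1})$. So for small $r$ the map $u_s$ is an immersion there. In the notation of \eqref{est:H}, $\lambda$ is comparable to $|z|^{m-1}+s$, and uniformly in $s$
$$|B|\leq C|z|^{3m-1}\lambda^{-1}\leq C|z|^2\lambda^2,\quad|u_s|\leq C|z|\lambda,\quad|\Delta u_s|\leq C|z|^m\lambda^2,\quad|\na^2u_s|\leq C.$$
Hence $|H|\leq Cr$ on this disc. We fix $r$ with $Cr<\eps$. On $\{r\leq|z|\leq2r\}$ the maps $u_s$ converge smoothly to the minimal immersion $u$ as $s\to0$. So any small $s$ will do. \qed

\subsection{Proof of Lemma \ref{lem:sard}}
Write the maps $H^3$-close to a harmonic sphere $u$ as $\exp_u\xi$. In this chart the Euler--Lagrange operator is a smooth map $H^3\to H^1$. Its linearisation is the Jacobi operator, which is elliptic and self-adjoint. By the implicit function theorem, the small $\xi$ that are mapped into the kernel of the Jacobi operator form a smooth finite dimensional manifold. This manifold contains all harmonic maps near $u$, and they are critical points of the restriction of $E$ to it.

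Since $H^3(S^2,N)$ is separable, countably many such manifolds cover all harmonic spheres. A finite sum of energies is thus a critical value of a smooth function on one of the countably many finite products of these manifolds. The lemma follows from Sard's theorem. \qed

\end{document}
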